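\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\Cobs}{C_{\mathrm{obs}}}
\DeclareMathOperator{\dv}{div}

\title{The exact Hausdorff gauge of observable sets\\ for the heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Dirichlet heat equation on a bounded domain of $\R^n$, for instance a $C^1$ domain. We prove that it is observable in any time from every set of positive Hausdorff content for the critical gauge $r^{n-1}(\log\frac1r)^{-1/2}$. On each such domain, a regular gauge has this property only if it is dominated by the critical one. In the same sense, $r^{n-1}(\log\frac1r)^{-1}$ is the exact gauge for the cost $e^{C/T}$. These results hold for analytic coefficients. For Lipschitz coefficients we obtain observability with a larger power of the logarithm, and hence from every set of dimension greater than $n-1$. The proof rests on a spectral estimate over a short time interval, whose constant can be of critical size only along a sparse sequence of frequencies.
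\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\subsection{Observability of the heat equation and gauge functions}

Let $n\ge1$ and let $\Omega\subset\R^n$ be a bounded connected open set. Let $A$ be a real symmetric, uniformly elliptic matrix with Lipschitz entries on $\overline\Omega$. We consider real solutions of
\begin{equation}\label{eq:heat}
\begin{cases}
\partial_tu-\dv(A\nabla u)=0&\text{in }(0,T)\times\Omega,\\
u=0&\text{on }(0,T)\times\partial\Omega,\\
u(0,\cdot)=u_0\in L^2(\Omega).
\end{cases}
\end{equation}
Let $L=-\dv(A\nabla\cdot)$ be the Dirichlet operator, $(\varphi_j)$ a real orthonormal basis of eigenfunctions with eigenvalues $(\lambda_j)$, and $\Pi_\Lambda$ the projector on the span of the $\varphi_j$ with $\lambda_j\le\Lambda$. For $t>0$, the function $u(t)=e^{-tL}u_0$ is bounded and continuous in $\Omega$. We use the notion of observability of Green, Le Balc'h, Martin and Orsoni \cite{GLMO24}.

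\begin{definition}
For $\omega\subset\Omega$ and $T>0$, let $\Cobs(\omega,T)\in(0,\infty]$ be the least constant such that all solutions of \eqref{eq:heat} satisfy
\[
\|u(T)\|_{L^\infty(\Omega)}\le\Cobs(\omega,T)\int_0^T\sup_{x\in\omega}|u(t,x)|\,dt .
\]
We say that \eqref{eq:heat} is observable from $\omega$ at time $T$ if $\Cobs(\omega,T)<\infty$.
\end{definition}

Throughout the paper we assume the spectral estimate on balls: for every ball $B\Subset\Omega$ there is $C>0$ such that
\begin{equation}\label{H}\tag{H}
\|\Pi_\Lambda v\|_{L^2(\Omega)}\le Ce^{C\sqrt\Lambda}\|\Pi_\Lambda v\|_{L^2(B)}\qquad\forall\Lambda>0,\ \forall v\in L^2(\Omega).
\end{equation}
It holds in both of the following cases.
\begin{itemize}
\item $A=I$ and $\Omega$ is Lipschitz and locally star-shaped \cite[Theorem 3]{AEWZ14}. This is the setting of \cite{GLMO24}, and it includes $C^1$ domains and convex domains.
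\item $A$ is Lipschitz and $\Omega$ is $C^{1,1}$ \cite[Theorem 1]{BM23}.
\end{itemize}

A \emph{gauge} is a nondecreasing function $h:(0,1]\to(0,\infty)$ with $h(0^+)=0$. Its Hausdorff content is
\[
\cC^h(E)=\inf\Big\{\sum_jh(r_j)\ ;\ E\subset\bigcup_jB(x_j,r_j),\ r_j\le1\Big\}.
\]
It has the same null sets as the Hausdorff measure of gauge $h$. We write $\cC^s$ when $h(r)=r^s$, and $\cH^s$ for the $s$-dimensional Hausdorff measure. We call $h$ \emph{regular} if, near $0$, $h(r)/r^{n-1}$ is nondecreasing and $h(r)/r^n$ is nonincreasing. In other words, $h$ describes a dimension between $n-1$ and $n$ at all small scales. The basic examples are
\[
h_\beta(r)=r^{n-1}\Big(\log\frac er\Big)^{-\beta},\qquad\beta>0.
\]
A set of Hausdorff dimension greater than $n-1$ has positive $h_\beta$-content for every $\beta$. The condition $\cC^{h_\beta}(\omega)>0$ becomes weaker as $\beta$ decreases.

\subsection{Main results}

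Our main theorem determines all regular gauges that guarantee observability.

\begin{theorem}\label{thm:main}
Assume that $A$ is real analytic in $\Omega$, for instance $A=I$. If $\omega\subset\Omega$ satisfies $\cC^{h_{1/2}}(\omega)>0$, then \eqref{eq:heat} is observable from $\omega$ at every time $T>0$.

Moreover, for a regular gauge $h$ the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item \eqref{eq:heat} is observable at every time from every $\omega\subset\Omega$ with $\cC^h(\omega)>0$.
\item For every compact $\omega\subset\Omega$ with $\cC^h(\omega)>0$, \eqref{eq:heat} is observable from $\omega$ at some time.
\item $h(r)=O\big(r^{n-1}(\log\frac1r)^{-1/2}\big)$ as $r\to0$.
\end{enumerate}
\end{theorem}

There is an equally exact criterion for the cost.

\begin{theorem}\label{thm:cost}
Assume that $A$ is real analytic in $\Omega$, and let $\frac12<\beta\le1$. If $\cC^{h_\beta}(\omega)>0$, there is $C>0$ such that
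\begin{equation}\label{eq:cost}
\Cobs(\omega,T)\le C\exp\big(CT^{-\frac1{2\beta-1}}\big)\qquad\forall T>0.
\end{equation}
Conversely, if $h$ is regular and $h\ne O(h_\beta)$, there is a compact $\omega\subset\Omega$ with $\cC^h(\omega)>0$ for which \eqref{eq:cost} holds with no constant $C$. In particular, the exact gauge for the cost $Ce^{C/T}$ is $h_1$.
\end{theorem}

Analyticity enters the positive results only through an upper bound for nodal sets. Without it we obtain the following.

\begin{theorem}\label{thm:lip}
There is $a=a(n)\ge1$ such that the following holds for Lipschitz $A$. If $\cC^{h_{a/2}}(\omega)>0$, then \eqref{eq:heat} is observable from $\omega$ at every time. If $\cC^{h_a}(\omega)>0$, in particular if $\dim_{\cH}(\omega)>n-1$, then $\Cobs(\omega,T)\le Ce^{C/T}$ for some $C>0$ and all $T>0$.
\end{theorem}

We now compare these statements with earlier work.
\begin{itemize}
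\item Observability from \textit{\textbf{open sets}} is due to Lebeau and Robbiano \cite{LR95} and to Fursikov and Imanuvilov \cite{FI96}. Sets of \textit{\textbf{positive measure}} are treated in \cite{AEWZ14}.
\item For \textit{\textbf{Lipschitz coefficients}}, Burq and Moyano \cite{BM23} allow $\dim_{\cH}(\omega)>n-\varepsilon$, with a small unspecified $\varepsilon=\varepsilon(n)$. Theorem~\ref{thm:lip} lowers this to the optimal threshold $n-1$.
\item The main theorem of \cite{GLMO24} gives the cost $Ce^{C/T}$ when $A=I$ and $\dim_{\cH}(\omega)>n-1$. Nodal sets of eigenfunctions show that $n-1$ cannot be lowered.
\item \textit{\textbf{Logarithmic gauges}} were introduced in this problem by Huang, Wang and Wang \cite{HWW24}. For $n=1$ they prove observability with the gauge $h_{1/2}(r)(\log\log\frac1r)^{-\alpha}$, $\alpha>\frac32$, and give counterexamples for $h_\beta$, $\beta<\frac12$. For $n\ge2$ they use $h_{3/2}(r)(\log\log\frac1r)^{-\alpha}$, $\alpha>\frac52$.
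\item The closest result is that of Xie \cite{Xie26}. For smooth $\Omega$ and analytic $A$, it gives observability for $h_\beta$ with $\beta>\frac12$, in every dimension. It also gives \eqref{eq:cost} for $\frac12<\beta<1$, the cost $Ce^{C/T}$ for $\beta>1$, and this cost with an extra factor $\log^4(e+1/T)$ in the exponent for $\beta=1$. The endpoint $\beta=\frac12$ is left open there \cite[Remark 1.2]{Xie26}. We settle this endpoint, remove the logarithmic loss at $\beta=1$, and prove the converse statements on every domain satisfying \eqref{H}.
\end{itemize}

\begin{remark}\label{rem:endpoint}
Two features of the subcritical theory are lost at $\beta=\frac12$, already for $\Omega=(0,1)$ and $A=1$.

First, the usual spectral estimate is too weak. Take a Cantor set $\omega$ whose $k$-th generation has $2^k$ intervals of length $e^{-4^k}$, with centres $x_i$. It has positive $h_{1/2}$-content. The function $v=\sin(\pi x)\prod_i(\cos\pi x-\cos\pi x_i)$ is a sum of eigenfunctions with eigenvalues $O(4^k)$, and $\sup_\omega|v|\le C^{2^k}e^{-4^k}\|v\|_{L^2}$. So the best constant in $\|\Pi_\Lambda v\|_{L^2}\le C_\Lambda\sup_\omega|\Pi_\Lambda v|$ is at least $e^{c\Lambda}$ for all large $\Lambda$. The Lebeau--Robbiano iteration does not converge with such a constant.

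Second, $\Cobs$ cannot be bounded in terms of the content. The sets $\omega_k=\{x\in[\frac14,\frac34]\,;\ \mathrm{dist}(x,\mathbb Z/k)\le e^{-k^2}\}$ have $h_{1/2}$-content bounded below. The datum $\sin(k\pi x)$ shows that $\Cobs(\omega_k,T)\to\infty$ when $T<\pi^{-2}$.
\end{remark}

The proof therefore uses the time variable. Observing on $\omega$ during a short time controls the elliptic lift of a sum of eigenfunctions on a cylinder $E=\omega\times[-\frac12,\frac12]$. Suppose that a lift of frequency $N$ is of size $e^{-q}$ on $E$, with $q\gg N$. Then most of $E$ lies within $e^{-q/2}$ of its nodal set, whose area is $O(N)$. For the gauge $h_{1/2}$ this gives only $q=O(N^2)$. The new point is that this bound cannot be nearly attained often. Once it is nearly attained, $E$ is confined to a very thin set, in which lifts of higher frequency have little nodal area. The comparison of two frequencies is Lemma~\ref{lem:two}.

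Section~\ref{sec:pos} proves the positive statements and Section~\ref{sec:neg} the converse ones.

\section{Proof of the observability estimates}\label{sec:pos}

In this section $a=1$ if $A$ is analytic. Otherwise $a=a(n)$ is the exponent in (E3) below. We fix $\beta\in[\frac a2,a]$ and $\omega\subset\Omega$ with $\cC^{h_\beta}(\omega)>0$. The constants $c,C$ may depend on $\Omega$, $A$, $\beta$ and $\omega$.

By countable subadditivity, there is a ball $B(x_0,5R)\Subset\Omega$ such that the compact set $K=\overline\omega\cap\overline B(x_0,R/2)$ has positive $h_\beta$-content. For $f$ continuous in $\Omega$ we have $\sup_K|f|\le\sup_\omega|f|$, so it is enough to observe on $K$. After a translation and a parabolic dilation we may assume that $x_0=0$ and $R=1$.

We use the standard bound \cite{Dav89}
\begin{equation}\label{eq:ultra}
\|e^{-tL}\|_{L^2\to L^\infty}\le Ct^{-n/4},\qquad\text{whence}\qquad\|\Pi_{N^2}v\|_{L^\infty}\le CN^{n/2}\|v\|_{L^2}.
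\end{equation}

\subsection{The spectral estimate over a short time}

\begin{theorem}\label{thm:spec}
There is a nondecreasing sequence $(p_k)_{k\ge0}$ with
\begin{equation}\label{eq:pk}
2^k\le p_k\le C2^{ka/\beta},\qquad\sum_{k\ge0}4^{-k}p_k<\infty,
\end{equation}
such that, for $N=2^k$ and every $v$ in the range of $\Pi_{N^2}$,
\begin{equation}\label{eq:spec}
\|v\|_{L^2(\Omega)}\le e^{p_k}\int_0^{1/N}\sup_{x\in K}|(e^{tL}v)(x)|\,dt .
\end{equation}
\end{theorem}

When $\beta=a/2$, the pointwise bound in \eqref{eq:pk} is only $p_k\le C4^k$, and the convergence of the series is the main point.

We deduce Theorem~\ref{thm:spec} from an elliptic statement. Let $d=n+1$, and let $B_r$ denote the ball of radius $r$ centred at the origin of $\R^d$. A \emph{solution} will mean a real function $U(x,y)$ on $B_4$ such that
\begin{equation}\label{eq:ell}
\dv_x(A\nabla_xU)+\partial_y^2U=0 .
\end{equation}
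For $N\ge1$, let $\cU_N$ be the set of solutions with $\sup_{B_4}|U|\le1$ and $\sup_{B_1}|U|\ge e^{-N}$. Put
\[
E=K\times[-\tfrac12,\tfrac12]\subset B_1,\qquad\psi(N)=\sup_{U\in\cU_N}\log\frac1{\sup_E|U|}.
\]
The function $\psi$ is nondecreasing, and constant solutions show that $\psi(N)\ge N$.

\begin{proposition}\label{prop:ell}
We have $\psi(N)\le CN^{a/\beta}$ for $N\ge1$, and $\sum_{k\ge0}4^{-k}\psi(2^k)<\infty$.
\end{proposition}

\subsection{Proof of the elliptic estimate}

Frostman's lemma \cite[Lemma 3.1.1]{BP17} gives a probability measure on $K$ whose mass in any ball of radius $r\le1$ is at most $Ch_\beta(r)$. Its product with Lebesgue measure on $[-\frac12,\frac12]$ is a probability measure $\mu$ on $E$ with
\begin{equation}\label{eq:frost}
\mu(B(z,r))\le Cr^{d-1}\Big(\log\frac er\Big)^{-\beta},\qquad0<r\le1.
\end{equation}
For a solution $U\not\equiv0$, write
\[
Z_U=\{U=0\},\qquad\cN_U(z,r)=\log\frac{\sup_{B(z,2r)}|U|}{\sup_{B(z,r)}|U|}.
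\]
We need three known facts.
\begin{enumerate}[label=(E\arabic*)]
\item \emph{Interior regularity.} We have $\|U\|_{C^{1,1/2}(B_3)}\le C\sup_{B_4}|U|$. Also $r|\nabla U(z)|\le C\sup_{B(z,r)}|U|$ for $z\in B_1$ and $r\le1$.
\item \emph{Propagation of smallness for gradients} \cite[Theorem 5.1]{LM18}. For every $m>0$ there are $C>0$ and $\gamma\in(0,1)$ such that, if $F\subset B_1$ and $\cC^{d-1}(F)\ge m$, then
\[
\sup_{B_1}|\nabla U|\le C\big(\sup_F|\nabla U|\big)^\gamma\big(\sup_{B_3}|\nabla U|\big)^{1-\gamma}.
\]
\item \emph{Upper bound for nodal sets.} There are $\kappa\ge2$, $r_0\in(0,\frac12]$ and $C>0$ such that, for $z\in B_1$ and $0<\kappa r\le R\le r_0$,
\[
\cH^{d-1}(Z_U\cap B(z,r))\le Cr^{d-1}\big(1+\cN_U(z,R)\big)^a .
\]
For analytic coefficients this holds with $a=1$ \cite{DF88,Lin91}. For Lipschitz coefficients it holds with some $a=a(n)$, by Logunov's polynomial bound \cite{Log18}; see \cite[Section 3.1]{LM18} for this setting. These bounds are usually stated with the largest doubling index of the balls of radius $O(r)$ centred near $z$. That index is at most $C(1+\cN_U(z,R))$, by almost monotonicity of the doubling index \cite{GL86}, \cite[Section 2.3]{LM18}.
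\end{enumerate}

The first lemma shows that, near a point where the gradient is not too small, the density of the nodal set improves at small scales. Set $r_1=(r_0/\kappa)^2$.

\begin{lemma}\label{lem:upper}
Let $U$ be a solution with $|U|\le1$. Let $z\in B_1$ satisfy $|\nabla U(z)|\ge e^{-D}$, with $D\ge0$. Then
\[
\cH^{d-1}(Z_U\cap B(z,r))\le Cr^{d-1}\Big(1+\frac D{\log(1/r)}\Big)^a,\qquad0<r\le r_1 .
\]
\end{lemma}

\begin{proof}
Let $J$ be the number of integers $j\ge0$ with $2^j\kappa r\le r_0$. Since $r\le r_1$, we have $J\ge\frac12\log_2(1/r)$. By (E1), $\sup_{B(z,\kappa r)}|U|\ge cre^{-D}$. Hence
\[
\sum_{j=0}^{J-1}\cN_U(z,2^j\kappa r)=\log\frac{\sup_{B(z,2^J\kappa r)}|U|}{\sup_{B(z,\kappa r)}|U|}\le D+\log\frac Cr .
\]
One of the terms is therefore at most $C(1+D/\log(1/r))$. Apply (E3) with the corresponding radius $R=2^j\kappa r$.
\end{proof}

Next, if a solution is very small on $E$, then most points of $E$ are very close to a nondegenerate piece of its nodal set.

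\begin{lemma}\label{lem:lower}
There are constants $C_1$ and $C_2\ge8$, with $3e^{-C_2/2}\le r_1$, such that the following holds. Let $U\in\cU_N$ satisfy $\sup_E|U|\le e^{-q}$ with $q\ge C_2N$. Set
\[
G_U=\{z\in E\ ;\ |\nabla U(z)|\ge e^{-C_1N}\},\qquad\rho=e^{-q/2}.
\]
Then $\mu(G_U)\ge\frac34$, and $\cH^{d-1}(Z_U\cap B(z,\rho))\ge c\rho^{d-1}$ for every $z\in G_U$.
\end{lemma}

\begin{proof}
The oscillation of $U$ on $B_1$ is at least $e^{-N}-e^{-q}\ge\frac12e^{-N}$, so $\sup_{B_1}|\nabla U|\ge\frac14e^{-N}$. Suppose that $\mu(E\setminus G_U)>\frac14$. Then $\cC^{d-1}(E\setminus G_U)\ge c$ by \eqref{eq:frost}. By (E1) and (E2) we get $\frac14e^{-N}\le Ce^{-\gamma C_1N}$, with $C$ and $\gamma$ independent of $C_1$. We fix $C_1$ so large that this is false for all $N\ge1$.

Let $z\in G_U$ and $|w|\le\rho$. By (E1), and since $|U(z)|\le\rho^2$,
\[
|U(z+w)-\nabla U(z)\cdot w|\le C\rho^{3/2}=C\rho e^{-q/4}\le\tfrac14\rho|\nabla U(z)|,
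\]
provided that $C_2$ is large enough. Let $e=\nabla U(z)/|\nabla U(z)|$. For $w'\perp e$ with $|w'|\le\rho/2$, the values of $U$ at $z+w'\pm\frac\rho2e$ have opposite signs. So the projection of $Z_U\cap B(z,\rho)$ on $e^\perp$ contains a disc of radius $\rho/2$.
\end{proof}

We come to the key step. Counting the balls that meet a sublevel set by means of nodal area is an argument of Logunov and Malinnikova \cite[Section 3.2]{LM18}. Here we apply it to two different solutions at two different scales.

\begin{lemma}\label{lem:two}
Let $V\in\cU_M$ and $U\in\cU_N$ satisfy $\sup_E|V|\le e^{-p}$ and $\sup_E|U|\le e^{-q}$, where $p\ge C_2M$ and $q\ge\max(p,C_2N)$. Then
\[
q^{\beta/a}\le CM\Big(1+\frac Np\Big).
\]
\end{lemma}

\begin{proof}
Let $S=G_V\cap G_U$, so that $\mu(S)\ge\frac12$. Let $\sigma=e^{-p/2}$ and $\rho=e^{-q/2}$. Then $\rho\le\sigma\le r_1/3$.

\medskip
\textbf{Step 1: Covering at scale $\sigma$, using $V$.} Let $z_1,\dots,z_I$ be a maximal $2\sigma$-separated subset of $S$. The balls $B(z_i,\sigma)$ are disjoint. By Lemma~\ref{lem:lower}, each contains a part of $Z_V$ of area at least $c\sigma^{d-1}$. Their union is covered by a bounded number of balls of radius $r_1$ centred in $S$. By Lemma~\ref{lem:upper}, each of the latter contains a part of $Z_V$ of area at most $CM^a$. Hence
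\[
I\sigma^{d-1}\le CM^a .
\]

\textbf{Step 2: Covering at scale $\rho$, using $U$.} Let $z'_1,\dots,z'_J$ be a maximal $2\rho$-separated subset of $S$. The balls $B(z_j',\rho)$ are disjoint and lie in $\bigcup_iB(z_i,3\sigma)$. We apply Lemma~\ref{lem:lower} at the points $z_j'$ and Lemma~\ref{lem:upper} at the points $z_i\in G_U$. Since $\log\frac1{3\sigma}\ge\frac p4$, this gives
\[
cJ\rho^{d-1}\le\sum_{i=1}^I\cH^{d-1}(Z_U\cap B(z_i,3\sigma))\le CI\sigma^{d-1}\Big(1+\frac Np\Big)^a\le CM^a\Big(1+\frac Np\Big)^a .
\]

\textbf{Step 3: Conclusion.} The balls $B(z_j',2\rho)$ cover $S$. By \eqref{eq:frost},
\[
\tfrac12\le\mu(S)\le CJ\rho^{d-1}q^{-\beta}\le CM^a\Big(1+\frac Np\Big)^aq^{-\beta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ell}]
Let $U\in\cU_N$ satisfy $\sup_E|U|\le e^{-q}$ with $q\ge C_2N$. Lemma~\ref{lem:two} with $V=U$, $M=N$ and $p=q$ gives $q\le CN^{a/\beta}$. Since $a/\beta\ge1$, we obtain $\psi(N)\le CN^{a/\beta}$. If $\beta>a/2$, the series converges and the proof is complete.

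Let now $\beta=a/2$. Call $k$ \emph{exceptional} if $2^{k/2}\ge2C_2$ and $\psi(2^k)\ge2^{3k/2}$. The other indices give a finite contribution to the series. List the exceptional indices as $k_1<k_2<\cdots$. Given $j$, put
\[
i=\lceil j/2\rceil,\qquad M=2^{k_i},\qquad N=2^{k_j},\qquad p=\tfrac12\psi(M),\qquad q=\tfrac12\psi(N).
\]
Then $p\ge\frac12M^{3/2}\ge C_2M$, and likewise $q\ge C_2N$. Also $q\ge p$. By the definition of $\psi$, there are $V$ and $U$ as in Lemma~\ref{lem:two}. Consequently
\[
\frac{\psi(N)}{N^2}\le C\Big(\frac MN+\frac Mp\Big)^2\le C\Big(\frac{M^2}{N^2}+\frac1M\Big).
\]
As $k_j-k_i\ge j-i$ and $k_i\ge i$, the right-hand side is at most $C2^{-j/2}$. This is summable in $j$.
\end{proof}

\subsection{Proof of the spectral estimate}

We use the elliptic lift of \cite{Lin91,JL99} in its even form, which is determined by the time derivatives of the parabolic solution. Passing from a parabolic to an elliptic equation in one more variable goes back to Landis and Oleinik \cite{LO74}. Analyticity in time is used for observability in \cite{AEWZ14}.

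\begin{proof}[Proof of Theorem~\ref{thm:spec}]
Let $N=2^k$ and $v=\sum_{\lambda_j\le N^2}c_j\varphi_j$, with $\|v\|_{L^2}=1$. The function
\[
U(x,y)=\sum_{\lambda_j\le N^2}c_j\cosh(\sqrt{\lambda_j}\,y)\varphi_j(x)=\sum_{m\ge0}\frac{y^{2m}}{(2m)!}(L^mv)(x)
\]
solves \eqref{eq:ell}.

\medskip
\textbf{Step 1: Lower bound on $E$.} By \eqref{eq:ultra}, $\sup_{B_4}|U|\le CN^{n/2}e^{4N}$. Since $U(\cdot,0)=v$, \eqref{H} gives $\sup_{B_1}|U|\ge C^{-1}e^{-CN}$. So there is an integer $b\ge1$, independent of $k$ and $v$, such that $e^{-2^{b-1}N}U\in\cU_{2^bN}$. It follows that
\begin{equation}\label{eq:low}
\sup_E|U|\ge e^{-\psi(2^{k+b})}.
\end{equation}

\textbf{Step 2: Upper bound on $E$.} Let $\eta$ be the integral in \eqref{eq:spec}. Fix $x\in K$ and consider the entire function
\[
F(\zeta)=\int_0^{\zeta/N}(e^{tL}v)(x)\,dt .
\]
We have $|F|\le\eta$ on $[0,1]$. By \eqref{eq:ultra}, $|F|\le e^{CN}$ for $|\zeta|\le4$. The two-constants theorem in the slit disc $\{|\zeta|<4\}\setminus[0,1]$ gives $|F|\le\eta^\theta e^{CN}$ for $|\zeta|\le2$, with an absolute constant $\theta\in(0,1)$. Cauchy's estimates then give
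\[
|(L^mv)(x)|=N^{m+1}|F^{(m+1)}(0)|\le N^{m+1}m!\,\eta^\theta e^{CN}.
\]
Since $(m!)^2\le(2m)!$, summing the series yields $|U(x,y)|\le Ne^{Ny^2}\eta^\theta e^{CN}$. Thus $\sup_E|U|\le\eta^\theta e^{CN}$, with a larger $C$.

Comparing with \eqref{eq:low} and using $\psi(N)\ge N$, we obtain \eqref{eq:spec} with $p_k=C\psi(2^{k+b})$. Proposition~\ref{prop:ell} gives \eqref{eq:pk}.
\end{proof}

\subsection{The Lebeau--Robbiano iteration}

We use the telescoping form of the method of \cite{LR95}, as in \cite{Mil10,DM12,AEWZ14}. The time steps are dictated by the sequence $(p_k)$.

\begin{proof}[Proof of the positive statements of Theorems~\ref{thm:main}, \ref{thm:cost} and \ref{thm:lip}]
Let $u$ solve \eqref{eq:heat}. Let $N=2^k$ and $0\le s<t$, with $\tau=t-s\ge2/N$. Put $u^+=u-\Pi_{N^2}u$. For $t'\in[t-1/N,t]$ we have $t'-s\ge\tau/2\ge N^{-2}$, so \eqref{eq:ultra} gives
\[
\|u^+(t')\|_{L^\infty}\le CN^{n/2}\|u^+(t'-N^{-2})\|_{L^2}\le CN^{n/2}e^{-N^2\tau/2}\|u(s)\|_{L^2}.
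\]
Also $\|u^+(t)\|_{L^2}\le e^{-N^2\tau}\|u(s)\|_{L^2}$. We apply \eqref{eq:spec} to $v=\Pi_{N^2}u(t)$, for which $e^{(t-t')L}v=u(t')-u^+(t')$. This yields
\[
e^{-p_k}\|u(t)\|_{L^2}\le\int_s^t\sup_K|u(t')|\,dt'+C_3N^{n/2}e^{-N^2\tau/2}\|u(s)\|_{L^2}.
\]
Choose $\tau=\tau_k:=C_44^{-k}p_{k+1}$, with $C_4\ge1$. Since $p_{k+1}\ge2N$, we have $\tau_k\ge2/N$. For $C_4$ large and independent of $k$, the coefficient of $\|u(s)\|_{L^2}$ is at most $e^{-p_{k+1}}$.

By \eqref{eq:pk}, $\sum_k\tau_k<\infty$. Given $T>0$, let $k_0\ge0$ be the least integer with $\sum_{k\ge k_0}\tau_k\le T/2$. Set $t_{k_0}=T/2$ and $t_{k+1}=t_k-\tau_k$. Then
\[
e^{-p_k}\|u(t_k)\|_{L^2}-e^{-p_{k+1}}\|u(t_{k+1})\|_{L^2}\le\int_{t_{k+1}}^{t_k}\sup_K|u(t)|\,dt,\qquad k\ge k_0 .
\]
We sum over $k$, noting that $e^{-p_k}\|u(t_k)\|_{L^2}\le e^{-p_k}\|u_0\|_{L^2}\to0$. We then use \eqref{eq:ultra} between $T/2$ and $T$, and obtain
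\[
\Cobs(K,T)\le CT^{-n/4}e^{p_{k_0}}<\infty .
\]
With $\beta=a/2$, this is the first assertion of Theorems~\ref{thm:main} and \ref{thm:lip}.

If $\beta>a/2$, put $\alpha=a/\beta\in[1,2)$. Then $\sum_{j\ge k}\tau_j\le C2^{-k(2-\alpha)}$, so $2^{k_0}\le C(1+T^{-1/(2-\alpha)})$. Hence $p_{k_0}\le C(1+T^{-\alpha/(2-\alpha)})$, and
\[
\Cobs(K,T)\le C\exp\big(CT^{-\frac a{2\beta-a}}\big).
\]
For $a=1$ this is \eqref{eq:cost}. For $\beta=a$ it is the second assertion of Theorem~\ref{thm:lip}.
\end{proof}

\section{Sets of positive content that are not observable}\label{sec:neg}

In this section $A$ is real analytic in $\Omega$. We build Cantor sets that are extremely close to the nodal sets of infinitely many eigenfunctions. In dimension one this is the Liouville-type obstruction of \cite{Dol73,HWW24}. On a general domain, we first need to know that nodal sets are well spread.

Below, $\varphi$ denotes a real eigenfunction with $\|\varphi\|_{L^2}=1$ and eigenvalue $N^2\ge1$. The function $\varphi(x)e^{Ny}$ solves \eqref{eq:ell}, and is bounded by $e^{CN}$ for $|y|\le1$ by \eqref{eq:ultra}. By interior analytic estimates (\cite{MN57}, see \cite[Section 4.1]{LM20}), $\varphi$ extends holomorphically near any point of $\Omega$ to a complex neighbourhood independent of $N$. We can therefore fix a small cube $Q_0\Subset\Omega$, of side $\rho_0<1$, such that
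\begin{equation}\label{eq:hol}
\varphi\text{ is holomorphic and }|\varphi|\le e^{C_5N}\text{ on the polydisc of radius }2\rho_0\text{ about each point of }Q_0 .
\end{equation}

\subsection{Measures carried by nodal sets}

The next lemma follows the proof by Donnelly and Fefferman \cite{DF88} of the lower bound in Yau's conjecture.

\begin{lemma}\label{lem:nodal}
There is $C_0=C_0(n)$ with the following property. For every cube $Q\subset Q_0$ of side $\delta$ there is $C_Q$ such that, if $N\ge C_Q$, then the set $\{\varphi=0\}\cap\operatorname{int}Q$ carries a probability measure $\nu_Q$ satisfying
\[
\nu_Q(Q')\le C_0\Big(\frac r\delta\Big)^n+C_Q\frac{r^{n-1}}N\qquad\text{for every cube $Q'$ of side }r .
\]
\end{lemma}

\begin{proof}
Let $\varrho=R/N$, where $R$ is fixed in Step 1, and assume that $12\varrho\le\delta$. Let $\frac12Q$ be the concentric cube of side $\delta/2$. The constants $c_Q$ and $C_Q$ do not depend on $\varphi$.

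\medskip
\textbf{Step 1: A weighted mean vanishes.} For $x\in\frac12Q$, let $\xi(z)=1-|z-x|^2/\varrho^2$ and $\chi=(\xi_+)^2\in W^{2,\infty}$. Put $W=\varrho^2(\dv(A\nabla\chi)+N^2\chi)$. In $B(x,\varrho)$ we have
\[
W=8\varrho^{-2}A(z)(z-x)\cdot(z-x)-4\xi\dv_z\big(A(z)(z-x)\big)+R^2\xi^2\ge c(1-\xi)-C\xi+R^2\xi^2 .
\]
Fix $R$ large, depending only on $A$ and $n$. Then $W$ lies between two positive constants on $B(x,\varrho)$. Integration by parts gives
\begin{equation}\label{eq:mean}
\int_{B(x,\varrho)}\varphi W=0 .
\end{equation}

\textbf{Step 2: Good points.} Let $x_Q$ be the centre of $Q$ and $F(z)=e^{-C_5N}\varphi(x_Q+\delta z/4)$. By \eqref{eq:hol} and \eqref{H}, Lemma~\ref{lem:DF} applies to $F$ with $D=C_QN$ and $s=12\varrho/\delta$. The product $Ds$ is independent of $N$. By Chebyshev's inequality, there is a set $X\subset\frac12Q$ with $|X|\ge\frac12|\frac12Q|$ such that
\[
\varphi(x)\ne0,\qquad\max_{w\in\mathbb C^n,\ |w_i|\le3\varrho}|\varphi(x+w)|\le C_Q|\varphi(x)|\qquad\text{for }x\in X.
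\]
Fix $x\in X$ and let $f=\varphi/\varphi(x)$. By Cauchy's estimates, $|\nabla f|\le C_Q/\varrho$ on $B(x,2\varrho)$. Thus $f\ge\frac12$ on $B(x,c_Q\varrho)$. By \eqref{eq:mean}, there is $x'\in B(x,\varrho)$ with $f(x')\le-c_Q$. So, for some $\eta=\eta_Q\in(0,1)$, we have $f>0$ on $B(x,\eta\varrho)$ and $f<0$ on $B(x',\eta\varrho)$.

To each $w\perp x'-x$ with $|w|<\eta\varrho$, associate the first zero of $\varphi$ on the segment from $x+w$ to $x'+w$. This map is Borel. Let $\nu_x$ be the image under it of the normalized $(n-1)$-dimensional measure on the disc of these $w$. For $n=1$ this is a Dirac mass. Then $\nu_x$ is carried by $\{\varphi=0\}\cap B(x,2\varrho)$. Projecting along $x'-x$ shows that $\nu_x(Q')\le C_Q(r/\varrho)^{n-1}$ for every cube $Q'$ of side $r$.

\medskip
\textbf{Step 3: Averaging.} A maximal $4\varrho$-separated subset of $X$ has at least $c(n)(\delta/\varrho)^n$ points. Let $\nu_Q$ be the average of the measures $\nu_x$ over this subset. The balls $B(x,2\varrho)$ are disjoint and lie in $\operatorname{int}Q$. A cube $Q'$ of side $r$ meets at most $C(n)(1+r/\varrho)^n$ of them. If $r\ge\varrho$, this gives $\nu_Q(Q')\le C_0(r/\delta)^n$. If $r<\varrho$, it gives $\nu_Q(Q')\le C_Q(\varrho/\delta)^n(r/\varrho)^{n-1}\le C_Qr^{n-1}/N$.
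\end{proof}

\subsection{The Cantor construction}

\begin{proposition}\label{prop:cantor}
Let $\frac12\le\beta\le1$, and let $h$ be a regular gauge with $\limsup_{r\to0}h(r)/h_\beta(r)=\infty$. There are a compact set $\omega\subset\Omega$ with $\cC^h(\omega)>0$, normalized eigenfunctions $\phi_j$ with eigenvalues $N_j^2\ge1$, and numbers $\ell_j\to\infty$, such that
\[
N_j=o(\ell_j^\beta),\qquad\sup_\omega|\phi_j|\le e^{-\ell_j/2}.
\]
\end{proposition}

\begin{proof}
Write $h(r)=r^{n-1}g(r)$. Shrinking $Q_0$, we may assume that $g$ is nondecreasing and $g(r)/r$ is nonincreasing on $(0,\rho_0]$. The hypothesis then forces $h(r)/r^n\to\infty$ as $r\to0$. We take $Q_0$ half-open and use its half-open dyadic subcubes, whose sides are $2^{-k}\rho_0$.

\medskip
\textbf{Step 1: Scales and frequencies.} Since $g(r/2)\ge g(r)/2$, there is a sequence of dyadic sides $\rho\to0$ along which $m:=g(\rho)\ell^\beta\to\infty$, where $\ell=\log(1/\rho)$. As $g$ is bounded, $\ell^\beta/\sqrt m\to\infty$. The min-max principle gives $\lambda_k\asymp k^{2/n}$, so there is an eigenvalue $N^2$ with $N\asymp\ell^\beta/\sqrt m$. We obtain a sequence of pairs $(\rho,N)$ along which
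\begin{equation}\label{eq:pairs}
\rho\to0,\qquad N\to\infty,\qquad Ng(\rho)\to\infty,\qquad N=o\big((\log\tfrac1\rho)^\beta\big).
\end{equation}

\textbf{Step 2: The induction.} Let $M=1/h(\rho_0)$. We select a subsequence $(\rho_j,N_j)_{j\ge1}$ of these pairs and construct probability measures $\mu_j$. Each $\mu_j$ has constant density on every dyadic cube of side $\rho_j$, and
\begin{equation}\label{eq:ind}
\mu_j(Q')\le Mh(r)\qquad\text{for every dyadic cube $Q'$ of side }r .
\end{equation}
The normalized Lebesgue measure $\mu_0$ on $Q_0$ satisfies \eqref{eq:ind}, since $h(r)/r^n$ is nonincreasing.

Suppose that $\mu_{j-1}$ is given, with density at most $D$. Choose a dyadic side $\delta\le\rho_{j-1}$ such that $C_0Dr^n\le\frac M2h(r)$ for all $r\le\delta$. Then take $(\rho_j,N_j)$ far along the sequence \eqref{eq:pairs}, with $\rho_j<\delta$. Let $\phi_j$ be a normalized eigenfunction with eigenvalue $N_j^2$. Using the measures of Lemma~\ref{lem:nodal} for $\phi_j$, put
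\[
\nu=\sum_{Q\text{ dyadic of side }\delta}\mu_{j-1}(Q)\,\nu_Q .
\]
Let $Q'$ be dyadic of side $r$. If $r\ge\delta$, then $\nu(Q')=\mu_{j-1}(Q')\le Mh(r)$. If $\rho_j\le r<\delta$, then
\[
\nu(Q')\le C_0Dr^n+C'\frac{r^{n-1}}{N_j}\le\Big(\frac M2+\frac{C'}{N_jg(\rho_j)}\Big)h(r),\qquad C'=D\delta^n\max_QC_Q .
\]
The constant $C'$ does not depend on the pair $(\rho_j,N_j)$. By \eqref{eq:pairs}, we can choose this pair so that $\nu(Q')\le Mh(r)$.

Define $\mu_j$ by spreading the mass of $\nu$ uniformly in each dyadic cube of side $\rho_j$. Then \eqref{eq:ind} holds for $r\ge\rho_j$. It follows for $r<\rho_j$ because $h(r)/r^n$ is nonincreasing.

The support $K_j$ of $\mu_j$ is contained in $K_{j-1}$. It is a union of closed cubes of side $\rho_j$, each containing a zero of $\phi_j$. Put $\ell_j=\log(1/\rho_j)$. By \eqref{eq:hol} and Cauchy's estimates,
\[
\sup_{K_j}|\phi_j|\le C\rho_je^{C_5N_j}\le e^{-\ell_j/2}.
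\]
The last inequality holds if the pair is far enough along the sequence, since $N=o(\log\frac1\rho)$.

\medskip
\textbf{Step 3: The limit set.} Let $\omega=\bigcap_jK_j$, and consider a cover of $\omega$ by open balls of radii $r_i\le1$. If some $r_i\ge\rho_0$, then $\sum_ih(r_i)\ge h(\rho_0)$. Suppose that all $r_i<\rho_0$. By compactness, the balls cover $K_j$ for some $j$. Each ball meets at most $C(n)$ dyadic cubes of side in $(r_i/2,r_i]$. So \eqref{eq:ind} gives $1\le C(n)M\sum_ih(r_i)$. Hence $\cC^h(\omega)>0$.
\end{proof}

\begin{proof}[End of the proof of Theorems~\ref{thm:main} and \ref{thm:cost}]
In Theorem~\ref{thm:main}, (iii) implies (i) by Section~\ref{sec:pos}, and (i) clearly implies (ii).

Let $\beta\in[\frac12,1]$, let $h\ne O(h_\beta)$ be regular, and let $\omega$ be given by Proposition~\ref{prop:cantor}. The solution $u=e^{-N_j^2t}\phi_j$ satisfies
\[
\|u(T)\|_{L^\infty}\ge|\Omega|^{-1/2}e^{-N_j^2T},\qquad\int_0^T\sup_\omega|u(t)|\,dt\le e^{-\ell_j/2}.
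\]
Therefore
\[
\Cobs(\omega,T)\ge|\Omega|^{-1/2}\exp\big(\ell_j/2-N_j^2T\big)\qquad\forall j\ge1,\ \forall T>0 .
\]
If $\beta=\frac12$, then $N_j^2=o(\ell_j)$, so $\Cobs(\omega,T)=\infty$ for every $T$. This shows that (ii) implies (iii).

If $\beta>\frac12$, take $T_j=\ell_j/(4N_j^2)$. Then $\Cobs(\omega,T_j)\ge|\Omega|^{-1/2}e^{\ell_j/4}$, whereas $T_j^{-1/(2\beta-1)}=o(\ell_j)$. So \eqref{eq:cost} fails for every $C$.
\end{proof}

\subsection{Open questions}

We do not claim that the power of the logarithm in Theorem~\ref{thm:lip} is optimal. Our proof gives the gauge $h_{a/2}$ whenever (E3) holds with exponent $a$. The power-law counterexamples to Yau's upper bound announced in \cite{OAI26} indicate that $a=1$ is not available for general smooth coefficients.

\begin{question}
What is the exact gauge for the class of Lipschitz, or smooth, coefficients?
\end{question}

The boundary of $\Omega$ enters our arguments only through \eqref{H}. A positive answer to the next question would extend Theorems~\ref{thm:main} and \ref{thm:cost}, for $A=I$, to all bounded Lipschitz domains.

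\begin{question}
Does \eqref{H} hold for the Laplacian on every bounded Lipschitz domain?
\end{question}

\appendix
\section{Growth of holomorphic functions at small scales}

The following lemma is a variant of an estimate of Donnelly and Fefferman \cite[Section 5]{DF88}. We prove it in the form used above.

\begin{lemma}\label{lem:DF}
Let $F$ be holomorphic in $\{z\in\mathbb C^n\,;\ |z_i|<5\}$, with $|F|\le1$ and $\max_{[-1,1]^n}|F|\ge e^{-D}$. Then, for $0<s\le1$,
\[
\int_{[-1,1]^n}\Big(\log\frac{\max_{|w_i|\le s}|F(x+w)|}{|F(x)|}\Big)^{1/2}dx\le C(n)\sqrt{Ds}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: One variable.} Let $v\le0$ be subharmonic in $\{|z|<5\}$, with $v(x_0)\ge-D$ for some $x_0\in[-1,1]$. We claim that
\begin{equation}\label{eq:1d}
\int_{-1}^1|v|\le CD,\qquad\int_{-1}^1\Big(\sup_{|w|\le s}v(x+w)-v(x)\Big)^{1/2}dx\le C\sqrt{Ds}.
\end{equation}
Write the Riesz decomposition of $v$ in $\{|z|<4\}$, evaluate it at $x_0$, and use Harnack's inequality. This gives
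\[
v(z)=H(z)+\int_{|\zeta|<3}\log|z-\zeta|\,d\nu(\zeta),\qquad|z|\le2,
\]
where $\nu\ge0$ has mass at most $CD$ and $|H|+|\nabla H|\le CD$. The first inequality in \eqref{eq:1d} follows.

Put $\zeta^*=\zeta+is$ if $\operatorname{Im}\zeta\ge0$, and $\zeta^*=\zeta-is$ otherwise. For real $x\ne\zeta$ we have $|x-\zeta^*|\ge\max(s,|x-\zeta|)$. For $|w|\le s$ it follows that
\[
\log\Big|1+\frac w{x-\zeta}\Big|\le\operatorname{Re}\frac w{x-\zeta^*}+3\log\Big(1+\frac{s^2}{|x-\zeta|^2}\Big).
\]
Indeed, this is immediate if $|x-\zeta|<s$, and otherwise it follows from $\log|1+t|\le\operatorname{Re}t+\frac12|t|^2$. Hence, with $\Phi(x)=\int(x-\zeta^*)^{-1}d\nu(\zeta)$, for almost every $x\in[-1,1]$,
\[
\sup_{|w|\le s}v(x+w)-v(x)\le CDs+s|\Phi(x)|+3\int\log\Big(1+\frac{s^2}{|x-\zeta|^2}\Big)d\nu(\zeta).
\]
The integral in $x$ of the last term is at most $CDs$.

Let $\Phi_-$ be the part of $\Phi$ coming from $\operatorname{Im}\zeta<0$. It is bounded and holomorphic in the upper half-plane, where $\operatorname{Re}(i\Phi_-)\ge0$. Thus $|\Phi_-|^{1/2}\le\sqrt2\operatorname{Re}\big((i\Phi_-)^{1/2}\big)$. The Poisson formula at the point $i$ then gives
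\[
\int_{-1}^1|\Phi_-|^{1/2}\le C|\Phi_-(i)|^{1/2}\le C\sqrt D.
\]
The other part of $\Phi$ is treated in the lower half-plane. This proves \eqref{eq:1d}.

\medskip
\textbf{Step 2: Several variables.} Let $v_0=\log|F|$. Applying the first inequality in \eqref{eq:1d} to one variable at a time gives $\int_{[-1,1]^n}|v_0|\le C(n)D$. Define
\[
v_i(z)=\max_{|w|\le s}v_{i-1}(z+we_i),\qquad1\le i\le n.
\]
Then $v_0\le v_{i-1}\le0$. When the other variables are fixed in $[-1,1]$, the function $v_{i-1}$ is subharmonic in $z_i$ on $\{|z_i|<5\}$. On almost every such line we apply the second inequality in \eqref{eq:1d} to $v_{i-1}$, with $D$ replaced by $\int_{-1}^1|v_0|\,dx_i$. Integrating in the other variables and using the Cauchy--Schwarz inequality, we get
\[
\int_{[-1,1]^n}(v_i-v_{i-1})^{1/2}\le C(n)\sqrt{Ds}.
\]
Summing over $i$ completes the proof.
\end{proof}

\end{document}
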